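\documentclass[10pt]{amsart}
\usepackage{amscd, amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PGSp}{\operatorname{PGSp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\std}{\operatorname{std}}
\newcommand{\simi}{\operatorname{sim}}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\OO}{\mathcal O}
\newcommand{\bphi}{\bar{\phi}}

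\title{The Local Langlands Conjecture for $\GSp(2n)$ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70, 11S37, 22E50}

\begin{document}

\begin{abstract}
For every $n$ and every local field $F$ of characteristic $p>0$, including $p=2$, we construct a surjection from the irreducible representations of $\GSp_{2n}(F)$ to its $L$-parameters, with fibers of the predicted size. It refines the semisimple parametrization of Genestier and Lafforgue. It also satisfies the formal degree conjecture and the Gross--Prasad--Rallis criterion for genericity.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a local field of characteristic $p>0$, with Weil group $W_F$, and put $WD_F=W_F\times \SL_2(\C)$. For a split reductive group $G$, write $\Pi(G)$ for the set of isomorphism classes of irreducible smooth representations of $G(F)$. Write $\Phi(G)$ for the set of conjugacy classes of $L$-parameters $WD_F\to G^{\vee}$. The local Langlands conjecture asks for a natural surjection $\Pi(G)\to\Phi(G)$ whose fibers are governed by component groups. For $\GL_n$, this is a theorem of Laumon, Rapoport and Stuhler \cite{LRS}.

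\vskip 5pt

For general $G$, Genestier and Lafforgue \cite{GeL} attach to $\pi\in\Pi(G)$ a semisimple parameter $L^{ss}(\pi):W_F\to G^{\vee}$. It should be the semisimplification
\[ \phi^{ss}(w)=\phi\bigl(w,\diag(|w|^{1/2},|w|^{-1/2})\bigr) \]
of the $L$-parameter $\phi$ of $\pi$. Their construction does not supply the restriction of $\phi$ to $\SL_2(\C)$. Nor does it say which parameters occur, or how many representations share a parameter.

\vskip 5pt

In this paper we settle these questions for $G=\GSp_{2n}$, whose dual group is $\GSpin_{2n+1}(\C)$. Let $\lambda$ be the similitude character of $G$. Let
\[ \std:\GSpin_{2n+1}(\C)\to\SO_{2n+1}(\C) \quad\text{and}\quad \simi:\GSpin_{2n+1}(\C)\to\C^{\times} \]
be dual to the inclusions of $\Sp_{2n}$ and of the center. Throughout, the words ``tempered'' and ``discrete series'' allow a twist by a character. The statement below is modeled on the theorem of Gan and Takeda \cite{GT} for $p$-adic $\GSp_4$.

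\vskip 10pt

\noindent{\bf \underline{Main Theorem}}
\vskip 5pt

\noindent Let $n\geq 1$ and let $F$ be any local field of positive characteristic. There exists a surjection with finite fibers
\[ L:\Pi(\GSp_{2n})\longrightarrow\Phi(\GSp_{2n}),\qquad \pi\mapsto\phi_{\pi}, \]
for which the following hold.

\vskip 5pt
\noindent (i) $\pi$ is tempered if and only if $\phi_\pi(W_F)$ is bounded modulo the center. It is a discrete series representation if and only if the image of $\phi_\pi$ lies in no proper Levi subgroup. Moreover, $L$ is compatible with the Langlands classification.

\vskip 5pt
\noindent (ii) The fiber $L_\phi$ over $\phi$ is in bijection with the set of characters of the elementary abelian $2$-group
\[ A_\phi=\pi_0\bigl(Z_{G^\vee}(\phi)/Z(G^\vee)\bigr). \]
If $\phi$ is tempered, exactly one member of $L_\phi$ is generic, and it corresponds to the trivial character.

\vskip 5pt
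\noindent (iii) The central character of $\pi$ is $\simi\circ\phi_\pi$. For every character $\chi$ of $F^\times$, one has $L(\pi\otimes(\chi\circ\lambda))=\phi_\pi\otimes\chi$.

\vskip 5pt
\noindent (iv) $\phi_\pi^{ss}=L^{ss}(\pi)$.

\vskip 5pt
\noindent (v) Let $\pi$ be supercuspidal and let $\tau$ be a supercuspidal representation of $\GL_r(F)$. The Plancherel measure $\mu(s,\tau\boxtimes\pi,\psi)$ for induction to $\GSp_{2n+2r}(F)$ equals
\[ \gamma(s,\phi_\tau\otimes\std\phi_\pi,\psi)\,\gamma(-s,\phi_\tau^\vee\otimes\std\phi_\pi,\overline\psi)\,
\gamma(2s,\wedge^2\phi_\tau,\psi)\,\gamma(-2s,\wedge^2\phi_\tau^\vee,\overline\psi). \]

\vskip 5pt
\noindent (vi) The formal degree conjecture of \cite{HII} holds. That is, with the measure of \S\ref{S:zero} and $\psi$ of conductor $\OO_F$, a discrete series representation $\pi\in L_\phi$ has
\[ d(\pi)=\frac{|\gamma(0,Ad\circ\phi,\psi)|}{2\,|A_\phi|},\qquad\text{where } Ad=\wedge^2\std. \]

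\vskip 5pt
\noindent (vii) $L_\phi$ has at most one generic member. It has one exactly when $L(s,Ad\circ\phi)$ has no pole at $s=1$.

\vskip 5pt
\noindent (viii) No other map satisfies (i) and (iv).
\hfill$\blacksquare$

\vskip 10pt

The closest earlier result is that of Ganapathy \cite{Ga}. She treated $n=2$ and $p\neq 2$ by transporting \cite{GT} across close local fields. Ganapathy and Varma \cite{GV} applied the same method to split classical groups for large $p$. Gan and Lomel\'i \cite{GLo} related the parameters of V. Lafforgue to Plancherel measures, and used this relation to study classical groups. Gan, Harris and Sawin \cite{GHS} studied the tempered completion of $L^{ss}$ for general groups. The behavior of the formal degree conjecture under close fields is examined in \cite{Kr}.

\vskip 5pt

Over $p$-adic fields, Xu \cite{X} constructed $L$-packets for $\GSp_{2n}$ and matched them with parameters up to quadratic twist. There are also recent results for general groups under restrictions on $p$. Cotner and Feng \cite{CF} prove that the semisimple parametrization has finite fibers, and Mishra \cite{Mi} constructs a correspondence over $p$-adic fields with $p$ large.

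\vskip 10pt

Our proof plays two fields against each other. Over $F$, the parameter $L^{ss}(\pi)$ takes values in $\GSpin_{2n+1}(\C)$ and has no twisting ambiguity, but one does not know its fibers. Over a close $p$-adic field $E$, the work of Arthur \cite{A} describes all the fibers, but only after composing with $\std$. Plancherel measures, which \cite{GT} uses in place of $\gamma$-factors, show that the two descriptions agree where both make sense. A lemma on parameters then shows that together they determine everything.

\vskip 5pt

The main obstacle is that a given $E$ sees only the representations of bounded level, and that $E$ becomes more ramified as it approaches $F$. One therefore needs to bound the level of a representation in terms of its parameter, {\em uniformly in $E$}. Depth estimates of this kind are the source of the restrictions on $p$ in \cite{Ga} and \cite{GV}. We obtain a uniform bound for all $p$ from a divisibility: the formal degree of a supercuspidal representation of large level is divisible by a large power of $p$. On the other hand, a theorem of Beuzart-Plessis \cite{BP} bounds the formal degree in terms of the parameter.

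\vskip 10pt

Section \ref{S:par} contains the lemmas on parameters, and Section \ref{S:zero} collects what we need in characteristic $0$. The uniform bound is proved in Section \ref{S:level}. Section \ref{S:close} recalls the results in characteristic $p$, and Section \ref{S:compare} compares the two sides. We define $L$ and compute its fibers in Section \ref{S:packets}, and finish the proof in Section \ref{S:rest}. Section \ref{S:global} gives a global application, the strong spin lifting over function fields.

\vskip 5pt

We end the introduction with three limitations of the theorem.
\begin{itemize}
\item[(a)] We do not construct $L$ over $p$-adic fields.
\item[(b)] The map $L$, and hence each packet, is independent of the auxiliary field $E$. The labeling in (ii) is transported from $E$, and when $|A_\phi|>2$ we do not prove that the labels of the non-generic members are independent of that choice.
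\item[(c)] We do not prove stability or endoscopic character identities.
\end{itemize}

\vskip 15pt

\section{\bf Parameters and Their Twists}\label{S:par}

In this section the non-archimedean local field $F$ may have any characteristic. Put $G_n=\GSp_{2n}$ and $H_n=\Sp_{2n}$. For $n=0$ we take $G_0=\GL_1$, with $\lambda$ the identity. We abbreviate $\pi\otimes(\chi\circ\lambda)$ to $\pi\otimes\chi$. The kernel of $\std$ is the center $\C^\times$ of $G_n^\vee$, and the twist $\phi\otimes\chi$ is formed using this center and class field theory.

\vskip 5pt

An element $\bphi\in\Phi(H_n)$ is determined by the underlying $(2n+1)$-dimensional representation $V$ of $WD_F$, which is orthogonal and has trivial determinant \cite[Thm. 8.1]{GGP}. The component group
\[ S_{\bphi}=\pi_0\bigl(Z_{\SO(V)}(\bphi)\bigr) \]
is an elementary abelian $2$-group. Each of its elements has a representative $s$ with $s^2=1$. Let $X(\bphi)$ be the group of quadratic characters generated by the determinants of the irreducible orthogonal constituents of $V$.

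\begin{Lem}\label{L:lifts}
The rule $\alpha(s)=\det(V^{s=-1})$ defines a surjective homomorphism $\alpha:S_{\bphi}\to X(\bphi)$. Suppose that $\phi\in\Phi(G_n)$ lifts $\bphi$. Then:
\begin{itemize}
\item[(i)] the lifts of $\bphi$ are the twists $\phi\otimes\chi$;
\item[(ii)] $\phi\otimes\chi\cong\phi$ if and only if $\chi\in X(\bphi)$;
\item[(iii)] $A_\phi=\ker\alpha$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $Y_i$ run over the irreducible orthogonal constituents of $V$. The centralizer of $\bphi$ in $\operatorname{O}(V)$ is the product of a connected group and the orthogonal groups of the multiplicity spaces of the $Y_i$. The character $\alpha(s)$ is the product of those $\det Y_i$ for which $s$ has determinant $-1$ on the multiplicity space. So $\alpha$ is a homomorphism on the component group. It is onto, even after restriction to $\SO(V)$, because $\operatorname{O}(V)=\SO(V)\times\{\pm1\}$ and $\det V=1$.

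Part (i) holds because $\ker(\std)$ is central. For $s\in Z_{\SO(V)}(\bphi)$ with a lift $\tilde s$, write $\tilde s\phi\tilde s^{-1}=\phi\otimes\chi_s$. The values of $\chi_s$ are central commutators, so they lie in $\{\pm1\}$. Hence $\chi_s$ depends only on the class of $s$ in $S_{\bphi}$, and we may assume $s^2=1$. Then we may take for $\tilde s$ the Clifford product of an orthonormal basis of $V^{s=-1}$. Conjugation by $\phi(w)$ multiplies this product by the determinant of $w$ on $V^{s=-1}$. Thus $\chi_s=\alpha(s)$, which gives (ii) and (iii).
\end{proof}

The next lemma is the reason that a semisimple parameter suffices to remove the twisting ambiguity. The uniqueness in it is known for general groups (cf. \cite{GHS}), but the present case has a short proof.

\begin{Lem}\label{L:ss}
(i) A tempered $\bphi\in\Phi(H_n)$ is determined by $\bphi^{ss}$.

(ii) Let $\bphi$ be tempered, and let $\nu:W_F\to G_n^\vee$ be a semisimple parameter with $\std\circ\nu\cong\bphi^{ss}$. There is a unique tempered $\phi\in\Phi(G_n)$ with $\phi^{ss}\cong\nu$, and it lifts $\bphi$.
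\end{Lem}

\begin{proof}
(i) Write $\bphi$ as a sum of terms $\rho\boxtimes S_a$. Here $\rho$ is an irreducible bounded representation of $W_F$, and $S_a$ is the irreducible $a$-dimensional representation of $\SL_2(\C)$. The multiplicity of $\rho\boxtimes S_a$ is the multiplicity of $\rho|\cdot|^{(a-1)/2}$ in $\bphi^{ss}$ minus that of $\rho|\cdot|^{(a+1)/2}$.

(ii) After conjugation we have $\std\circ\nu=\bphi^{ss}$. Let $\theta:\SL_2(\C)\to G_n^\vee$ be the unique lift of $\bphi|_{\SL_2(\C)}$, and put
\[ \nu_0(w)=\nu(w)\,\theta\bigl(\diag(|w|^{-1/2},|w|^{1/2})\bigr). \]
The conjugate of $\theta$ by $\nu_0(w)$ is again a lift of $\bphi|_{\SL_2(\C)}$, so it equals $\theta$. Hence $\phi(w,x)=\nu_0(w)\theta(x)$ is an $L$-parameter. It lifts $\bphi$, and $\phi^{ss}=\nu$.

By (i), any other solution also lifts $\bphi$, so it has the form $\phi\otimes\chi$ with $\nu\otimes\chi\cong\nu$. Lemma \ref{L:lifts}, applied to $\nu$, gives $\chi\in X(\bphi^{ss})$. It therefore suffices to show that $X(\bphi^{ss})\subset X(\bphi)$. An orthogonal constituent $\rho|\cdot|^j$ of $\bphi^{ss}$ has $j=0$, since $\rho$ is bounded. It thus comes from a constituent $\rho\boxtimes S_a$ of $\bphi$ with $a$ odd. This constituent is orthogonal, and its determinant is $(\det\rho)^a=\det\rho$.
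\end{proof}

Finally, we record a semisimple variant of the way in which \cite[\S 10]{GT} and \cite{GS} recover parameters from Plancherel measures. For semisimple representations $\Psi$ and $\rho$ of $W_F$, with $\rho$ irreducible, put
\[ \Gamma(s,\rho,\Psi)=\gamma(s,\rho\otimes\Psi^\vee,\psi)\,\gamma(-s,\rho^\vee\otimes\Psi,\overline\psi) \]
and
\[ \Delta(s,\rho)=\gamma(2s,\wedge^2\rho,\psi)\,\gamma(-2s,\wedge^2\rho^\vee,\overline\psi). \]
Recall that the $\gamma$-factor of a representation of $WD_F$ depends only on its semisimplification.

\begin{Lem}\label{L:divisor}
For $x\in\C$, the multiplicity $m(x)$ of $\rho|\cdot|^x$ in $\Psi$ is given by
\[ m(x)=-\sum_{j\geq1} j\cdot\ord_{s=x+j}\Gamma(s,\rho,\Psi). \]
\end{Lem}

\begin{proof}
Up to a nowhere vanishing entire function,
\[ \Gamma(s,\rho,\Psi)=\frac{L(1-s,\rho^\vee\otimes\Psi)\,L(1+s,\rho\otimes\Psi^\vee)}{L(s,\rho\otimes\Psi^\vee)\,L(-s,\rho^\vee\otimes\Psi)}. \]
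Its order at $s=x$ is therefore $2m(x)-m(x-1)-m(x+1)$. The function $m$ has finite support on $x+\Z$, so the sum telescopes.
\end{proof}

\vskip 15pt

\section{\bf The Results of Arthur, Kaletha and Beuzart-Plessis}\label{S:zero}

We first fix conventions, valid over any local field with residue field of size $q$. The standard Levi subgroups of $G_n$ are identified with the products $\GL_{n_1}\times\cdots\times\GL_{n_k}\times G_j$ by
\[ (a_1,\dots,a_k,g)\mapsto\diag\bigl(a_1,\dots,a_k,g,\lambda(g)a_k^*,\dots,\lambda(g)a_1^*\bigr), \]
where $a^*$ is the appropriate inverse transpose. Plancherel measures are defined as in \cite[\S 9]{GT}. On a split semisimple group of dimension $d$, we use the Haar measure for which the first principal congruence subgroup has volume $q^{-d}$. Formal degrees for $G_n$ are computed on $\PGSp_{2n}$.

\vskip 5pt

In the rest of this section, the field is a finite extension $E$ of $\mathbb Q_p$.

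\begin{Thm}\label{T:Arthur}
There is a surjection $\sigma\mapsto\bphi_\sigma$ from $\Pi(H_n)$ to $\Phi(H_n)$ with the following properties.
\begin{itemize}
\item[(a)] It is compatible with the Langlands classification. A representation is tempered (resp. a discrete series representation) exactly when its parameter is tempered (resp. discrete).
\item[(b)] Fix a Whittaker datum. For tempered $\bphi$, there is a bijection $\sigma\mapsto\eta_\sigma$ from the fiber over $\bphi$ to $\Irr(S_{\bphi})$. One has $\eta_\sigma=1$ exactly when $\sigma$ is generic for this datum.
\item[(c)] Conjugation by $g\in G_n(E)$ preserves each fiber. For tempered $\sigma$, it multiplies $\eta_\sigma$ by the character $s\mapsto\alpha(s)(\lambda(g))$.
\item[(d)] For tempered $\sigma$ and supercuspidal $\tau\in\Pi(\GL_r)$, the functions $\mu(s,\tau\boxtimes\sigma)$ and $\Gamma(s,\phi_\tau,\bphi_\sigma^{ss})\Delta(s,\phi_\tau)$ have the same divisor.
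\item[(e)] For $\sigma$ in the discrete series and $\psi$ of conductor $\OO_E$,
\[ d(\sigma)=|S_{\bphi_\sigma}|^{-1}\,|\gamma(0,\wedge^2\bphi_\sigma,\psi)|. \]
\item[(f)] The fiber over $\bphi$ has a generic member exactly when $L(s,\wedge^2\bphi)$ has no pole at $s=1$.
\end{itemize}
\end{Thm}

Parts (a) and (b) are due to Arthur \cite[Thms. 1.5.1 and 2.2.1, Prop. 8.3.2]{A}; for the uniqueness of the generic member, see \cite{At}. Part (d) is contained in the normalization of intertwining operators \cite[Prop. 2.3.1]{A}. Part (c) is Kaletha's formula for a change of Whittaker datum \cite{Kal} (see also \cite{X}). Part (e) is the theorem of Beuzart-Plessis \cite{BP}, and (f) is proved in \cite[Appendix B]{GI2}. The results on which \cite{A} was conditional have been supplied by \cite{AGIKMS} and \cite{HD}.

\vskip 5pt

By (c), the constituents of the restriction of $\pi\in\Pi(G_n)$ to $H_n(E)$ have a common parameter, which we denote by $\bphi_\pi$. They are tempered (resp. discrete series) exactly when $\pi$ is. They also have the same Plancherel measures as $\pi$, since the intertwining operators are given by the same integrals. Parts (i) and (ii) of the next proposition are in \cite{X}; we include the short deduction.

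\begin{Prop}\label{P:zero}
Let $\bphi\in\Phi(H_n)$ be tempered, and let $\Pi_{\bphi}=\{\pi\in\Pi(G_n):\bphi_\pi=\bphi\}$.
\begin{itemize}
\item[(i)] The twist classes in $\Pi_{\bphi}$ are in bijection with $\Irr(\ker\alpha)$. The generic representations form the class labeled by the trivial character.
\item[(ii)] For $\pi\in\Pi_{\bphi}$, one has $\pi\otimes\chi\cong\pi$ if and only if $\chi\in X(\bphi)$.
\item[(iii)] If $\bphi$ is discrete, then $d(\pi)=|\gamma(0,\wedge^2\bphi,\psi)|/(2|\ker\alpha|)$ for $\pi\in\Pi_{\bphi}$.
\end{itemize}
\end{Prop}

\begin{proof}
Restriction from $G_n(E)$ to $H_n(E)$ is multiplicity free \cite{AP}. By Clifford theory \cite{GK}, twist classes of representations $\pi$ correspond to $G_n(E)$-orbits of representations $\sigma$. Moreover, $\pi\otimes\chi\cong\pi$ exactly when $\chi\circ\lambda$ is trivial on the stabilizer of $\sigma$.

The evaluation map $E^\times\to\Irr(X(\bphi))$ is onto. So Theorem \ref{T:Arthur}(c) shows that the orbits are the fibers of $\sigma\mapsto\eta_\sigma|_{\ker\alpha}$. It also shows that the stabilizer of $\sigma$ is the common kernel of the characters $\chi\circ\lambda$ with $\chi\in X(\bphi)$. Since $G_n(E)$ permutes the Whittaker data of $H_n$ transitively, (i) and (ii) follow.

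For (iii), we may assume that $\pi$ is unitary. The map $H_n(E)\to\PGSp_{2n}(E)$ has kernel of order $2$, Jacobian $|2|$, and cokernel $E^\times/E^{\times2}$ of order $4/|2|$. Let $v$ be a unit vector in a constituent $\sigma$ of $\pi$. The function $|\langle\pi(g)v,v\rangle|^2$ is supported on the stabilizer of $\sigma$, which is a union of $4/(|2|\cdot|X(\bphi)|)$ cosets of the image of $H_n(E)$. By the Schur orthogonality relations, each coset contributes $|2|/(2d(\sigma))$ to its integral. Hence $d(\pi)=|X(\bphi)|\,d(\sigma)/2$. Now apply Theorem \ref{T:Arthur}(e).
\end{proof}

The following compatibility with supercuspidal supports is also known (cf. \cite{Mo}).

\begin{Lem}\label{L:support}
If a tempered $\pi\in\Pi(G_n)$ has supercuspidal support $\tau_1\boxtimes\cdots\boxtimes\tau_k\boxtimes\pi_0$, then
\[ \bphi_\pi^{ss}=\bphi_{\pi_0}^{ss}\oplus\bigoplus_i(\phi_{\tau_i}\oplus\phi_{\tau_i}^\vee). \]
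\end{Lem}

\begin{proof}
Call the right hand side $\Psi$. Plancherel measures are multiplicative \cite[Appendix B]{GI1}, and for general linear groups they are products of Rankin--Selberg $\gamma$-factors \cite{Sh}. Applying Theorem \ref{T:Arthur}(d) to $\pi$ and to $\pi_0$, we find that $\Gamma(s,\rho,\bphi_\pi^{ss})$ and $\Gamma(s,\rho,\Psi)$ have the same divisor for every irreducible $\rho$. Lemma \ref{L:divisor} finishes the proof.
\end{proof}

\vskip 15pt

\section{\bf A Uniform Bound for the Level}\label{S:level}

For $m\geq1$, let $K_m\subset G_n(\OO)$ be the principal congruence subgroup of level $\p^m$, and put $K_m^1=K_m\cap H_n$. Let $\Pi_m(G_n)$ be the set of irreducible representations with a nonzero $K_m$-fixed vector. We use the same notation for Levi subgroups.

\vskip 5pt

We recall two facts from \cite{BD}. An irreducible representation lies in $\Pi_m$ if and only if its supercuspidal support does. Also, $\Pi_m$ contains only finitely many supercuspidal representations up to unramified twist.

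\vskip 5pt

The first two lemmas hold in any characteristic.

\begin{Lem}\label{L:twist}
Let $\pi\in\Pi(G_n)$.
\begin{itemize}
\item[(i)] If $\pi^{K_m^1}\neq0$, then some twist of $\pi$ lies in $\Pi_m(G_n)$.
\item[(ii)] If $\pi$ and $\pi\otimes\chi$ both lie in $\Pi_m(G_n)$, then $\chi$ is trivial on $1+\p^m$.
\end{itemize}
\end{Lem}

\begin{proof}
The group $K_m$ is generated by $K_m^1$ and the elements $t_a=\diag(a,\dots,a,1,\dots,1)$ with $a\in1+\p^m$, and $\lambda(t_a)=a$. Both parts will follow once we show that each $t_a$ acts on $\pi^{K_m^1}$ by a scalar.

The commutator of $t_a$ with an element of $G_n(\OO)$ lies in $K_m^1$, and $t_a$ commutes with the diagonal torus. By the Cartan decomposition, conjugation by $t_a$ thus preserves every double coset $K_m^1gK_m^1$ in $G_n$. Let $e$ be the operator of averaging over $K_m^1$. Then $\pi(t_a)$ commutes with all the operators $e\pi(g)e$.

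If $e\pi\neq0$, the compact abelian group $\{t_a\}$ has an eigenvector $v\in e\pi$. Since $\pi$ is irreducible, the vectors $e\pi(g)v$ span $e\pi$. They all have the same eigencharacter as $v$.
\end{proof}

\begin{Lem}\label{L:dim}
Let $r\geq2$. If an irreducible smooth representation $W$ of $K_1^1$ is nontrivial on $K_{4r}^1$, then $q^{r-2}$ divides $\dim W$.
\end{Lem}

\begin{proof}
For a root $\beta$ of $H_n$, let $x_\beta$ be the root homomorphism. Put $u=1+xy$. The identity
\[ \begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}
=\begin{pmatrix}1&0\\y/u&1\end{pmatrix}\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}\begin{pmatrix}1&x/u\\0&1\end{pmatrix} \]
shows that the group generated by all the $x_\beta(\p^{2r})$ contains every $\beta^\vee(1+\p^{4r})$. As $H_n$ is simply connected, the Iwahori factorization shows that this group contains $K_{4r}^1$. So for some $\beta$, the restriction of $W$ to $x_\beta(\p)$ contains a character $\xi$ of $\p$ which is nontrivial on $\p^{2r}$.

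Conjugating by $\beta^\vee(a)$ with $a\in1+\p$, we see that $W$ also contains the character $x\mapsto\xi(a^2x)$. Suppose that this character equals $\xi$. Then $\xi$ is trivial on $(a^2-1)\p$, so that $(a-1)(a+1)\in\p^{2r}$. Hence $a\equiv\pm1\pmod{\p^r}$.

The orbit of $\xi$ therefore has at least $q^{r-1}/2\geq q^{r-2}$ elements, and $\dim W\geq q^{r-2}$. Finally, $\dim W$ is a power of $p$, because $K_1^1$ is a pro-$p$ group.
\end{proof}

\begin{Prop}\label{P:degree}
There is an integer $D(n,q)>0$ with the following property. Let $E$ be a $p$-adic field with residue field of size $q$, and let $r\geq2$. If $\sigma$ is a supercuspidal representation of $H_n(E)$ with $\sigma^{K_{4r}^1}=0$, then
\[ d(\sigma)\geq q^{r-2}/D(n,q). \]
\end{Prop}

\begin{proof}
Let $\mathfrak f$ run over the facets of the standard alcove, and let $P_{\mathfrak f}$ be the corresponding parahoric subgroups. Schneider and Stuhler \cite[II.3]{SS} construct a resolution of $\sigma$ whose term in degree $i$ is
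\[ \bigoplus_{\dim\mathfrak f=i}\operatorname{ind}_{P_{\mathfrak f}}^{H_n(E)}\sigma^{U_{\mathfrak f}}, \]
for suitable open normal subgroups $U_{\mathfrak f}\subset P_{\mathfrak f}$. These terms, and $\sigma$ itself, are finitely generated and projective. Taking their ranks with respect to the trace $f\mapsto f(1)$ on the Hecke algebra gives the Euler--Poincar\'e formula (cf. \cite[III.4]{SS})
\[ d(\sigma)=\sum_{\mathfrak f}(-1)^{\dim\mathfrak f}\,\frac{\dim\sigma^{U_{\mathfrak f}}}{\vol(P_{\mathfrak f})}. \]

Each $P_{\mathfrak f}$ contains $K_1^1$. Thus $\sigma^{U_{\mathfrak f}}$ is a representation of $K_1^1$ without $K_{4r}^1$-fixed vectors. By Lemma \ref{L:dim}, its dimension is divisible by $q^{r-2}$.

We have $\vol(P_{\mathfrak f})=[P_{\mathfrak f}:K_1^1]\,q^{-\dim H_n}$, and the indices $[P_{\mathfrak f}:K_1^1]$ depend only on $n$, $q$ and the type of $\mathfrak f$. Let $D(n,q)$ be their product. Then $D(n,q)\,d(\sigma)$ is a positive integer divisible by $q^{r-2}$.
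\end{proof}

Let $I^a$ denote the ramification subgroups of the Weil group, in the upper numbering. The main result of this section is:

\begin{Thm}\label{T:level}
For each integer $a\geq1$ there is an integer $m=m(n,q,a)\geq a$ with the following property. Let $E$ be any $p$-adic field with residue field of size $q$. Let $\pi$ be a tempered irreducible representation of $G_n(E)$ such that $\bphi_\pi$ is trivial on $I_E^a$. Then some twist of $\pi$ lies in $\Pi_m(G_n)$.
\end{Thm}

\begin{proof}
The case $n=0$ is trivial. A $d$-dimensional representation of $WD_E$ which is trivial on $I_E^a$ has Artin conductor at most $(a+1)d$.

Suppose first that $\pi$ is supercuspidal. Let $\sigma$ be a constituent of its restriction to $H_n(E)$, and put $d=\dim H_n$. The representation $\wedge^2\bphi_\pi$ is tempered of dimension $d$, so both $|L(1,\wedge^2\bphi_\pi)|$ and $|L(0,\wedge^2\bphi_\pi)|^{-1}$ are at most $2^d$. Theorem \ref{T:Arthur}(e) gives
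\[ d(\sigma)\leq4^d\,q^{(a+1)d/2}. \]
Choose $r\geq2$, depending only on $(n,q,a)$, so that $q^{r-2}/D(n,q)$ exceeds this bound. Then $\sigma^{K_{4r}^1}\neq0$ by Proposition \ref{P:degree}. By Lemma \ref{L:twist}(i), a twist of $\pi$ lies in $\Pi_{4r}(G_n)$.

In general, let $\tau_1\boxtimes\cdots\boxtimes\tau_k\boxtimes\pi_0$ be the supercuspidal support of $\pi$. By Lemma \ref{L:support}, $\bphi_{\pi_0}$ and all the $\phi_{\tau_i}$ are trivial on $I_E^a$. The theory of new vectors \cite{JPSS} shows that each $\tau_i$ lies in $\Pi_{n(a+1)}$. Twisting $\pi$ by $\chi$ twists $\pi_0$ by $\chi$ and leaves the $\tau_i$ unchanged. So by the first case, some twist of $\pi$ has its supercuspidal support in $\Pi_m$, with $m$ depending only on $(n,q,a)$. This twist lies in $\Pi_m(G_n)$.
\end{proof}

\vskip 15pt

\section{\bf The Results of Genestier-Lafforgue, Gan-Lomel\'i and Ganapathy}\label{S:close}

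From now on $F$ has characteristic $p$. We fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\C$. The following is proved in \cite{GeL}; see also the summary in \cite{GHS}.

\begin{Thm}\label{T:GL}
For each split reductive group $M$ over $F$, there is a map $L^{ss}$ from $\Pi(M)$ to the set of conjugacy classes of semisimple parameters $W_F\to M^\vee$, with the following properties.
\begin{itemize}
\item[(a)] It is compatible with products, central characters and twisting by characters. For $\GL_r$, it is the semisimplification of the correspondence of \cite{LRS}.
\item[(b)] It is compatible with passage to constituents of normalized parabolic induction.
\item[(c)] If $\varrho$ is a global parameter attached by V. Lafforgue \cite{VL} to a cuspidal representation $\Sigma$, then $L^{ss}(\Sigma_v)$ is the semisimplification of $\varrho_v$ at every place $v$.
\end{itemize}
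\end{Thm}

For $\pi\in\Pi(G_n)$, put $\Psi_\pi=\std\circ L^{ss}(\pi)$. It does not change when $\pi$ is twisted. If $\pi$ has supercuspidal support $\tau_1\boxtimes\cdots\boxtimes\tau_k\boxtimes\pi_0$, then (a) and (b) give
\begin{equation}\label{E:support}
\Psi_\pi=\Psi_{\pi_0}\oplus\bigoplus_i(\phi_{\tau_i}\oplus\phi_{\tau_i}^\vee).
\end{equation}

\begin{Thm}\label{T:Plan}
For supercuspidal $\pi\in\Pi(G_n)$ and $\tau\in\Pi(\GL_r)$,
\[ \mu(s,\tau\boxtimes\pi,\psi)=\Gamma(s,\phi_\tau,\Psi_\pi)\,\Delta(s,\phi_\tau). \]
\end{Thm}

\begin{proof}
This is the formula of Gan and Lomel\'i \cite[\S 6]{GLo}, combined with Theorem \ref{T:GL}(c). We recall their argument, to make clear that it places no condition on $p$.

The dual group of the Levi subgroup $\GL_r\times G_n\subset G_{n+r}$ acts on the dual nilpotent radical by $(\C^r\otimes\std)\oplus\wedge^2\C^r$. After an unramified twist, which only shifts $s$, we may assume that $\tau\boxtimes\pi$ has central character of finite order. Write $F=k_{v_0}$ for a global function field $k$. By \cite[Thm. 1.1]{GLo}, $\tau\boxtimes\pi$ is the component at $v_0$ of a cuspidal representation $\Sigma$ whose other components are all constituents of principal series.

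At each $v\neq v_0$, the analog of the formula follows from multiplicativity, the computation for $\SL_2$, and Theorem \ref{T:GL}(b). Now compare the functional equation of the global intertwining operators with the functional equations of the $L$-functions of a global parameter of $\Sigma$. By Theorem \ref{T:GL}(c), the factors away from $v_0$ cancel, and what remains is the formula at $v_0$.
\end{proof}

Next we turn to close fields. A $p$-adic field $E$ is {\em $l$-close} to $F$ if we are given an isomorphism $\OO_F/\p_F^l\cong\OO_E/\p_E^l$, together with uniformizers which correspond under it. Such fields exist for every $l$. Deligne \cite{D1} constructs an isomorphism
\[ W_F/I_F^l\cong W_E/I_E^l, \]
well defined up to conjugation. It respects the ramification filtrations and the character $|\cdot|$, and hence $L$-factors and conductors. Under class field theory, it induces the evident isomorphism $F^\times/(1+\p_F^l)\cong E^\times/(1+\p_E^l)$. We use a prime to denote transport from $F$ to $E$.

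\begin{Thm}\label{T:close}
Fix $N$ and $m$. If $l$ is large enough and $E$ is $l$-close to $F$, there are bijections $\pi\mapsto\pi'$ from $\Pi_m(M(F))$ to $\Pi_m(M(E))$, where $M$ runs over the groups $G_j$ and $\GL_j$ with $j\leq N$ and their standard Levi subgroups. They restrict to the corresponding bijections for smaller $m$, and have the following properties.
\begin{itemize}
\item[(a)] They commute with twisting by characters of $F^\times/(1+\p_F^m)$.
\item[(b)] A representation $\pi$ is supercuspidal, discrete series, tempered or generic exactly when $\pi'$ is. For discrete series, $d(\pi)=d(\pi')$.
\item[(c)] They respect supercuspidal supports and Langlands quotients.
\item[(d)] For supercuspidal $\tau\boxtimes\pi$, the functions $\mu(s,\tau\boxtimes\pi)$ and $\mu(s,\tau'\boxtimes\pi')$ have the same divisor.
\item[(e)] For general linear groups, $\phi_{\tau'}=(\phi_\tau)'$.
\end{itemize}
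\end{Thm}

The bijections come from Kazhdan's isomorphism of Hecke algebras of level $K_m$ \cite{Kaz}. This isomorphism matches double cosets, together with their volumes and their images under $\lambda$. That gives (a) and the equality of formal degrees.

The other assertions are due to Ganapathy \cite{Ga}, in the part of her paper which treats general split groups and all $p$. She proves that the isomorphism is compatible with parabolic induction, which gives (c), and that it preserves Plancherel measures. For (e), see also \cite{ABPS}.

\vskip 15pt

\section{\bf Comparison of Standard Parameters}\label{S:compare}

We now match $\Psi_\pi$ with the parameter of $\pi'$. No prior bound on the ramification of the latter is needed, because a count of dimensions takes its place.

\begin{Prop}\label{P:compare}
Fix $n$ and $m$. If $l$ is large enough and $E$ is $l$-close to $F$, then for every tempered $\pi\in\Pi_m(G_n(F))$, the representation $\Psi_\pi$ is trivial on $I_F^l$ and
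\[ \bphi_{\pi'}^{ss}=(\Psi_\pi)'. \]
\end{Prop}

\begin{proof}
Consider the supercuspidal representations $\pi_0\in\Pi_m(G_j(F))$ with $j\leq n$. There are finitely many up to twist, so the set $R$ of irreducible constituents of all the $\Psi_{\pi_0}$ is finite. For $\rho\in R$, let $\tau_\rho$ be the supercuspidal representation with parameter $\rho$. Choose $m_1\geq m$ so that every $\tau_\rho$ lies in $\Pi_{m_1}$. Then take $l$ so large that Theorem \ref{T:close} applies with $N=3n+1$ and level $m_1$, and that every $\rho\in R$ is trivial on $I_F^l$.

Fix $\pi_0$ and $\rho\in R$. By Theorems \ref{T:Plan}, \ref{T:close}(d,e) and \ref{T:Arthur}(d), the functions
\[ \Gamma(s,\rho,\Psi_{\pi_0})\,\Delta(s,\rho)\quad\text{and}\quad\Gamma(s,\rho',\bphi_{\pi_0'}^{ss})\,\Delta(s,\rho') \]
have the same divisor. So do $\Delta(s,\rho)$ and $\Delta(s,\rho')$, since Deligne's isomorphism preserves $L$-factors. By Lemma \ref{L:divisor}, the multiplicity of $\rho'$ in $\bphi_{\pi_0'}^{ss}$ equals that of $\rho$ in $\Psi_{\pi_0}$.

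Hence $\bphi_{\pi_0'}^{ss}$ contains $(\Psi_{\pi_0})'$. Both have dimension $2j+1$, so they are equal. The general case now follows from (\ref{E:support}), Lemma \ref{L:support} and Theorem \ref{T:close}(c,e).
\end{proof}

We say that $E$ is {\em close enough for $m$} if it is $l$-close to $F$ for some $l\geq m$ to which Theorem \ref{T:close} and Proposition \ref{P:compare} apply, for all the groups $G_j$ with $j\leq n$.

\vskip 15pt

\section{\bf The Map $L$ and Its Fibers}\label{S:packets}

In this section we define $L$ and prove parts (i)--(iv) of the Main Theorem.

\vskip 10pt
\noindent{\bf \underline{Tempered Representations}}
\vskip 5pt

Let $\pi\in\Pi(G_n(F))$ be tempered. Choose $m$ with $\pi\in\Pi_m$, and choose $E$ close enough for $m$. By Proposition \ref{P:compare}, the tempered parameter $\bphi_{\pi'}$ is trivial on $I_E^l$. It is therefore the transport of a tempered parameter $\bphi_\pi\in\Phi(H_n)$ over $F$, and
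\[ \bphi_\pi^{ss}=\Psi_\pi. \]
By Lemma \ref{L:ss}(i), this equation determines $\bphi_\pi$. So $\bphi_\pi$ is independent of all choices, and it is unchanged when $\pi$ is twisted. Moreover,
\begin{equation}\label{E:match}
(\bphi_\pi)'=\bphi_{\pi'}
\end{equation}
whenever $\pi\in\Pi_m$ and $E$ is close enough for $m$.

\vskip 5pt

By Lemma \ref{L:ss}(ii), there is a unique tempered $\phi_\pi\in\Phi(G_n)$ with $\phi_\pi^{ss}=L^{ss}(\pi)$, and it lifts $\bphi_\pi$. We set $L(\pi)=\phi_\pi$.

Property (iv) holds by definition. Property (iii) follows from Theorem \ref{T:GL}(a), the uniqueness of $\phi_\pi$, and the equality $\simi\circ\phi=\simi\circ\phi^{ss}$. Finally, $\pi$ is a discrete series representation exactly when $\pi'$ is. By (\ref{E:match}), this happens exactly when $\bphi_\pi$ is discrete, or equivalently when $\phi_\pi$ is.

\vskip 10pt
\noindent{\bf \underline{Tempered Fibers}}
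\vskip 5pt

Let $\phi\in\Phi(G_n)$ be tempered, and put $\bphi=\std\circ\phi$. Let $\Pi_{\bphi}$ be the set of tempered $\pi\in\Pi(G_n(F))$ with $\bphi_\pi=\bphi$. Choose $a\geq1$ such that $\bphi$ is trivial on $I_F^a$, and let $m=m(n,q,a)$ be given by Theorem \ref{T:level}. Note that $m$ is chosen before any $p$-adic field.

\begin{Lem}\label{L:levelp}
Every $\pi\in\Pi_{\bphi}$ has a twist in $\Pi_m(G_n(F))$.
\end{Lem}

\begin{proof}
Choose $m_1\geq m$ with $\pi\in\Pi_{m_1}$, and a field which is close enough for $m_1$. By (\ref{E:match}), $\bphi_{\pi'}$ is trivial on $I^a$. Theorem \ref{T:level} then gives a character $\chi'$ with $\pi'\otimes\chi'\in\Pi_m$.

Both $\pi'$ and $\pi'\otimes\chi'$ lie in $\Pi_{m_1}$. By Lemma \ref{L:twist}(ii), $\chi'$ is trivial on $1+\p^{m_1}$, so it is the transport of a character $\chi$ of $F^\times$. Since $(\pi\otimes\chi)'=\pi'\otimes\chi'$, we conclude that $\pi\otimes\chi\in\Pi_m$.
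\end{proof}

\begin{Prop}\label{P:orbits}
The twist classes in $\Pi_{\bphi}$ are in bijection with $\Irr(A_\phi)$. The generic representations form the class labeled by the trivial character. For $\pi\in\Pi_{\bphi}$, one has $\pi\otimes\chi\cong\pi$ if and only if $\chi\in X(\bphi)$.
\end{Prop}

\begin{proof}
Fix $E$ close enough for $m$. Let $X_m$ be the group of characters of
\[ F^\times/(1+\p_F^m)\cong E^\times/(1+\p_E^m). \]
By Theorem \ref{T:close} and (\ref{E:match}), the map $\pi\mapsto\pi'$ is an $X_m$-equivariant bijection
\[ \Pi_{\bphi}\cap\Pi_m(G_n(F))\longleftrightarrow\Pi_{\bphi'}\cap\Pi_m(G_n(E)) \]
which preserves genericity.

Every twist class in $\Pi_{\bphi}$ meets the left hand side, by Lemma \ref{L:levelp}. Every twist class in $\Pi_{\bphi'}$ meets the right hand side, by Theorem \ref{T:level}. By Lemma \ref{L:twist}(ii), each of these intersections is a single $X_m$-orbit, and every character fixing one of its members lies in $X_m$. So the twist classes in $\Pi_{\bphi}$ and $\Pi_{\bphi'}$ correspond bijectively, and they have corresponding stabilizers.

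Deligne's isomorphism identifies $S_{\bphi}$, $\alpha$ and $X(\bphi)$ with their analogs for $\bphi'$. The result now follows from Proposition \ref{P:zero} and Lemma \ref{L:lifts}(iii).
\end{proof}

The map $L$ sends each twist class in $\Pi_{\bphi}$ equivariantly to the set of lifts of $\bphi$. By Proposition \ref{P:orbits} and Lemma \ref{L:lifts}, both sets are homogeneous under the group of characters of $F^\times$, with the same stabilizer $X(\bphi)$. So $L$ is a bijection between them.

Thus each twist class contains exactly one representation with parameter $\phi$. This proves (ii) for tempered $\phi$. In particular, $L_\phi$ is nonempty.

\vskip 10pt
\noindent{\bf \underline{The General Case}}
\vskip 5pt

Each $\pi\in\Pi(G_n)$ is the Langlands quotient $J(\tau_1,\dots,\tau_k;\pi_0)$ for a unique datum. Here $\pi_0$ and the $\tau_i$ are tempered, and the exponents of the $\tau_i$ satisfy $e_1>\cdots>e_k>0$. Let $M$ be the corresponding Levi subgroup. We define $L(\pi)$ to be the composite
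\[ \begin{CD} WD_F @>{(\phi_{\tau_1},\dots,\phi_{\tau_k},\phi_{\pi_0})}>> M^\vee @>>> G_n^\vee. \end{CD} \]
This is the compatibility with the Langlands classification asserted in (i).

\vskip 5pt

By the Langlands classification for parameters \cite{SZ}, each $\phi\in\Phi(G_n)$ arises from a unique datum $(\phi_1,\dots,\phi_k;\phi_0)$ of the same kind, and its centralizer is contained in $M^\vee$. Centralizers in general linear groups are connected, and so is the center of each $G_j^\vee$. Hence $A_\phi=A_{\phi_0}$. If $\tau_i$ is the representation with parameter $\phi_i$, then
\begin{equation}\label{E:packet}
L_\phi=\{J(\tau_1,\dots,\tau_k;\pi_0):\pi_0\in L_{\phi_0}\}.
\end{equation}

This proves surjectivity, together with (i) and (ii). Property (iv) follows from Theorem \ref{T:GL}(b), and it implies the assertion about central characters. Finally, twisting $\pi$ by $\chi$ amounts to twisting $\pi_0$ by $\chi$, and likewise for parameters. So (iii) holds as well.

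\vskip 15pt

\section{\bf Formal Degrees, Genericity and Uniqueness}\label{S:rest}

We now prove the remaining parts of the Main Theorem. Property (v) is Theorem \ref{T:Plan}, since $\Psi_\pi$ is self-dual and is the semisimplification of $\std\circ\phi_\pi$.

\vskip 10pt
\noindent{\bf \underline{Formal Degrees}}
\vskip 5pt

Let $\pi\in L_\phi$ be a discrete series representation, and take $E$ close enough for its level. By Theorem \ref{T:close}(b), (\ref{E:match}) and Proposition \ref{P:zero}(iii),
\[ d(\pi)=d(\pi')=\frac{|\gamma(0,\wedge^2\bphi',\psi_E)|}{2\,|A_\phi|}, \]
where $\psi_E$ has conductor $\OO_E$. The numerator depends only on $L$-factors and the conductor, so it equals $|\gamma(0,Ad\circ\phi,\psi)|$.

The centralizer of $\phi$ in $\Spin_{2n+1}(\C)$ is an extension of $A_\phi$ by $\{\pm1\}$. So the denominator is the one predicted in \cite{HII}, and (vi) is proved.

\vskip 10pt
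\noindent{\bf \underline{Genericity}}
\vskip 5pt

Write $L_\phi$ as in (\ref{E:packet}). By the heredity of Whittaker models, $J(\tau_1,\dots,\tau_k;\pi_0)$ can be generic only if $\pi_0$ is the generic member of $L_{\phi_0}$. Let $\pi$ be this one candidate, and take $E$ close enough for its level. By Theorem \ref{T:close}, $\pi$ is generic exactly when
\[ \pi'=J(\tau_1',\dots,\tau_k';\pi_0') \]
is generic.

The restriction of $\pi'$ to $H_n(E)$ consists of the representations $J(\tau_1',\dots,\tau_k';\sigma_0)$, where $\sigma_0$ runs over the constituents of $\pi_0'$. They have parameter $(\std\circ\phi)'$.

Any generic representation of $H_n(E)$ with this parameter has the form $J(\tau_1',\dots,\tau_k';\sigma_0)$, with $\sigma_0$ generic and of parameter $\bphi_{\pi_0'}$. By Proposition \ref{P:zero}(i), such a $\sigma_0$ occurs in $\pi_0'$. So $\pi'$ is generic exactly when the fiber of $\Pi(H_n)$ over $(\std\circ\phi)'$ has a generic member.

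By Theorem \ref{T:Arthur}(f), this means that
\[ L(s,\wedge^2(\std\circ\phi)')=L(s,Ad\circ\phi) \]
has no pole at $s=1$. This proves (vii).

\vskip 10pt
\noindent{\bf \underline{Uniqueness}}
\vskip 5pt

A map satisfying (i) and (iv) sends a tempered $\pi$ to a tempered parameter with semisimplification $L^{ss}(\pi)$. By Lemma \ref{L:ss}, it agrees with $L$ on tempered representations. Compatibility with the Langlands classification then determines it everywhere. This proves (viii) and completes the proof of the Main Theorem.

\vskip 15pt

\section{\bf Strong Lifting from $\GSp_{2n}$ to $\GL_N$}\label{S:global}

Our last result is global. Let $k$ be a global function field, with ring of adeles $\A$. Let $\Sigma$ be a cuspidal representation of $\GSp_{2n}(\A)$ whose central character has finite order. Let $\varrho$ be a global parameter attached to it by \cite{VL}.

For each place $v$, the Frobenius semisimplification of the Weil--Deligne parameter of $\varrho_v$ defines an $L$-parameter $\phi_{\varrho,v}$. Theorem \ref{T:GL}(c) determines only its semisimplification. The Main Theorem allows us to identify its monodromy as well.

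\begin{Thm}
Suppose that $\Sigma$ is unramified and tempered at one place.

(i) At every place $v$ where $\Sigma_v$ is tempered or generic, $\phi_{\varrho,v}=L(\Sigma_v)$.

(ii) Suppose that every $\Sigma_v$ is tempered or generic. Let $r:\GSpin_{2n+1}(\C)\to\GL_N(\C)$ be an algebraic representation, for example the spin representation with $N=2^n$. Then there is an automorphic representation of $\GL_N(\A)$ whose $L$-parameter at every place $v$ is $r\circ L(\Sigma_v)$.
\end{Thm}

\begin{proof}
By L. Lafforgue \cite{LL}, each irreducible constituent of $\std\circ\varrho$ is pure with respect to our fixed isomorphism $\overline{\mathbb Q}_\ell\cong\C$. The hypothesis at one place forces all the weights to be $0$. By Deligne's theorem on local monodromy \cite[1.8.4]{D2}, $\phi_{\varrho,v}$ is then tempered for every $v$. By part (iv) of the Main Theorem, it has the same semisimplification $\nu$ as $L(\Sigma_v)$.

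If $\Sigma_v$ is tempered, the two parameters agree by Lemma \ref{L:ss}.

Suppose that $\Sigma_v$ is generic. The parameters with semisimplification $\nu$ correspond to the orbits of the centralizer of $\nu$ on the vector space of possible monodromy operators. An orbit is open exactly when the adjoint $L$-factor has no pole at $s=1$ \cite{CDFZ}. This condition holds for $L(\Sigma_v)$ by part (vii) of the Main Theorem, and it holds for $\phi_{\varrho,v}$ by temperedness. There is only one open orbit, so the two parameters agree. This proves (i).

For (ii), apply \cite{LL} to the irreducible constituents of $r\circ\varrho$ and form the isobaric sum. The correspondence of \cite{LL} is compatible with the local one at every place, so the claim follows from (i).
\end{proof}

\end{document}
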